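\documentclass[a4paper]{amsart}
\usepackage[all]{xy}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[in]{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\Ger}{\textsl{Ger}}
\newcommand{\FMan}{\textsl{FMan}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inp}{in}
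\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{$F$-manifolds via configurations of points in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We enlarge the little discs operad to an operad $\X$ of compact spaces whose homology has as its algebras precisely the formal $F$-manifolds of Hertling and Manin. The homology operad is Koszul, and $\X$ is rationally formal. The diagonal of $\X$ gives rise to a tensor product of arbitrary germs of $F$-manifolds, extending the tensor product of Frobenius manifolds.
\end{abstract}

\maketitle

\section*{Introduction}

An $F$-manifold, in the sense of Hertling and Manin \cite{HM}, is a manifold $M$ with an $\calO_M$-bilinear commutative associative product $\circ$ on the tangent sheaf $\calT_M$ such that
\begin{equation}\label{eq:HM}
\Lie_{X_1\circ X_2}(\circ)=X_1\circ\Lie_{X_2}(\circ)+X_2\circ\Lie_{X_1}(\circ).
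\end{equation}
This structure survives when one forgets the metric and the flat coordinates of a Frobenius manifold. Much of the algebraic theory of Frobenius manifolds comes from a single operad of spaces, formed by the moduli spaces of stable curves $\Mbar_{0,n+1}$. Formal Frobenius manifolds are the cyclic algebras over its homology \cite{KM94}. That homology operad is Koszul \cite{Getzler}, and it is the homotopy quotient of the Batalin--Vilkovisky operad by its unary generator \cite{DC,DCV,KMS}. The diagonal maps of the moduli spaces produce the tensor product of Frobenius manifolds \cite{Kaufmann,KM96}. The metric can be dispensed with here as long as a compatible flat structure is retained, see \cite[Sec.~5]{Manin05}.

For general $F$-manifolds, no such theory has been available. Manin \cite[Sec.~3.3]{Manin17} pointed out that \eqref{eq:HM}, viewed as an identity between the product and the bracket of vector fields, is cubic and so escapes quadratic duality. Dotsenko \cite{Dotsenko} determined the operad $\FMan$ defined by this identity: it is the associated graded of the pre-Lie operad for the filtration by powers of the ideal generated by the Lie bracket. His conjecture on an embedding of $\FMan$ was later proved by Laubie \cite{Laubie}. These results concern the Lie algebra of all vector fields, whereas the homology of $\Mbar_{0,n+1}$ acts on a single tangent space. The work closest to the latter viewpoint is that of Merkulov \cite{Merkulov,Merkulov06}, who found the Hertling--Manin equation among the relations of homotopy Gerstenhaber algebras, and so attached $F$-manifolds to algebras over the chains of the little discs operad.

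In this paper, we show that the whole picture exists for arbitrary $F$-manifolds. The Taylor coefficients of the product make a tangent space an algebra over a quadratic operad $\calF$. We prove that $\calF$ is Koszul, and that it is the integral homology of an explicit operad of compact spaces $\X$. A point of $\X(n)$ is a tree whose vertices carry configurations of points in the plane, of two kinds. Those of the first kind make up the Fulton--MacPherson model $\FM$ of the little discs operad, and those of the second kind kill its Lie bracket. Precisely, over $\QQ$ there is a homotopy pushout square
\[
\xymatrix{
L_\infty\ar[r]\ar[d] & \Ch(\FM)\ar[d]\\
\mathbf{1}\ar[r] & \Ch(\X)\simeq\calF ,
}
\]
where $\Ch$ denotes singular chains and $\mathbf 1$ is the trivial operad. Thus formal $F$-manifolds are the genus zero cohomological field theories for the spaces $\X(n)$. In particular, they can be tensored. We prove that the resulting tensor product does not depend on coordinates, preserves convergence, and recovers both the tensor product of Frobenius manifolds and the Thom--Sebastiani sum of singularities. No semisimplicity is assumed anywhere.

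Two ingredients of \cite{Dotsenko} play a role in our proof. The Koszul dual of $\calF$ turns out to be the first term of the Lie filtration of the Gerstenhaber operad, and we study it by means of a rewriting system, without appealing to a monomial order.

\subsection*{Conventions}
We refer to \cite{LV} for operads and Koszul duality. Operads are indexed by finite sets $N$, and we write $n=|N|$. Unless stated otherwise, they are empty (or zero) in arity $0$ and trivial in arity $1$. For $S\subset N$, the set $N/S$ is obtained by collapsing $S$ to one element, and $\circ_S$ is the composition at that element. Trees are rooted, their leaves are labelled by $N$, and each vertex $v$ has a set $\inp(v)$ of at least two inputs. Homology has integer coefficients by default. The chains $\Ch$ are normalised and have rational coefficients.

\section*{Formal $F$-manifolds and trees of configurations}

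We first introduce the two operads that we wish to compare.

\begin{definition}
The operad $\calF$ has a generator $\mu^N_\alpha$ of degree $2n-4$ for every finite set $N$ and every two-element subset $\alpha\subset N$; bijections act by relabelling. For every two distinct two-element subsets $\alpha,\beta\subset N$, it has the relation
\begin{equation}\label{eq:rel}
\sum_{S\supset\alpha,\ S\not\supset\beta}\mu^{N/S}_{\beta/S}\circ_S\mu^S_\alpha
=\sum_{S\supset\beta,\ S\not\supset\alpha}\mu^{N/S}_{\alpha/S}\circ_S\mu^S_\beta ,
\end{equation}
where $\beta/S$ denotes the image of $\beta$ in $N/S$. We write $\mu(a,b\,|\,I)$ for $\mu^N_\alpha$ when $\alpha=\{a,b\}$ and $I=N\setminus\alpha$.
\end{definition}

All generators have even degrees, so we can disregard the grading when we consider $\calF$-algebras.

\begin{lemma}\label{lm:Taylor}
Let $V$ be a finite-dimensional vector space over a field of characteristic zero. The formula
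\[
a\circ_t b=\sum_{k\ge0}\frac1{k!}\,\mu(a,b\,|\,\underbrace{t,\ldots,t}_k),\qquad a,b,t\in V,
\]
is a bijection between $\calF$-algebra structures on $V$ and $F$-manifold structures on the formal neighbourhood of $0\in V$.
\end{lemma}

\begin{proof}
Operations with the symmetries of the $\mu$'s are the same as Taylor coefficients of a commutative product. For $\alpha=\{a,b\}$ and $\beta=\{b,c\}$, the relations \eqref{eq:rel} are the Taylor coefficients of the equation $(a\circ b)\circ c=(b\circ c)\circ a$. For a commutative associative product, the difference of the two sides of \eqref{eq:HM} is a tensor \cite{HM}, so it suffices to test it on constant vector fields. There it reads
\[
\partial_{a\circ b}(c\circ d)+\partial_c(a\circ b)\circ d+\partial_d(a\circ b)\circ c
=\partial_{c\circ d}(a\circ b)+\partial_a(c\circ d)\circ b+\partial_b(c\circ d)\circ a .
\]
The Taylor coefficients of this equation are the relations \eqref{eq:rel} for $\alpha=\{a,b\}$ and $\beta=\{c,d\}$. The three terms on the left account for the subsets $S$ meeting $\beta$ in $\varnothing$, $\{c\}$ and $\{d\}$ respectively.
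\end{proof}

With the Koszul sign rule, the same statement holds for supermanifolds. We now pass to topology. Let $W_N=\CC^N/\CC$ be the vector space of configurations of possibly coinciding points in the plane, modulo translations. Let $C_N$ be the space of configurations of distinct points, modulo translations and positive dilations.

\begin{definition}
As an operad of sets, $\X$ is freely generated by the sets $U_N=C_N\sqcup W_N$, $n\ge2$. Thus a point of $\X(N)$ is a tree with each vertex $v$ decorated by a point of $C_{\inp(v)}$ or by a point of $W_{\inp(v)}$.
\end{definition}

The trees that use only the spaces $C_N$ form the Fulton--MacPherson operad $\FM$. In the topology that we put on $\X$ below, a configuration in $W_N$ whose clusters drift apart converges to a tree that records the positions of the clusters in $\FM$. For example, $\X(2)$ is a closed disc bounded by the circle $\FM(2)$. Here is our main result.

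\begin{theorem}\label{th:main}
The operad $\X$ is an operad of compact Hausdorff spaces containing $\FM$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is an isomorphism of graded operads $H_*(\X)\cong\calF$, and these groups are free abelian.
\item The operad $\calF$ is Koszul. Up to regrading, its Koszul dual is the suboperad of $H_*(\FM)$ spanned by the unit and the classes of positive degree.
\item The operad $\X$ is formal over $\QQ$, and $\Ch(\X)$ is the homotopy quotient of $\Ch(\FM)$ by the operad $L_\infty$.
\item The $S_n$-module $\calF(n)\otimes\QQ$ is the permutation module on the set of trees with $n$ labelled leaves. The series $\sum_{n\ge1}\sum_k\operatorname{rk}H_{2k}(\X(n))\,q^kx^n/n!$ is the compositional inverse of
\[
x-\frac{e^{qx}-(1+x)^q}{q}.
\]
\end{enumerate}
\end{theorem}

For $n=2,3,4,5$, the Poincar\'e polynomials are $1$, $1+3q$, $1+19q+6q^2$ and $1+80q+145q^2+10q^3$.

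The diagonal maps of $\X$ make the tensor product of two $\calF$-algebras an $\calF$-algebra. To state what this means geometrically, we use Kaufmann's tensor product diagrams \cite{Kaufmann} with the flat structures left out. In the following definition and theorem, germs are pointed, they are either all holomorphic or all formal over $\CC$, and each $F$-manifold has a unit vector field.

\begin{definition}\label{def:tensor}
Let $(M,\circ,e)$ and $(M',\circ,e')$ be germs of $F$-manifolds. A \emph{tensor product} of $M$ and $M'$ is a germ $P$ of an $F$-manifold with a map $\tau\colon M\times M'\to P$ for which there is an isomorphism of $\calO_{M\times M'}$-algebras
\[
\tau^*\calT_P\cong\calT_M\boxtimes\calT_{M'}\quad\text{taking}\quad d\tau(a,a')\quad\text{to}\quad a\otimes e'+e\otimes a'.
\]
\end{definition}

\begin{theorem}\label{th:tensor}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
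\item Any two germs of $F$-manifolds have a tensor product, unique up to a unique isomorphism compatible with $\tau$. This makes the groupoid of germs of $F$-manifolds symmetric monoidal.
\item In coordinates in which the units are constant, the diagonal of $\X$ computes the tensor product of formal germs.
\item The $F$-manifold underlying the tensor product of two Frobenius manifolds with flat units is the tensor product of the underlying $F$-manifolds. Likewise, for isolated hypersurface singularities $f$ and $g$, the base of the semiuniversal unfolding of $f(x)+g(y)$ is the tensor product of the bases for $f$ and $g$.
\end{enumerate}
\end{theorem}

The plan is as follows. We first construct a resolution of $\calF$ by algebraic means. We then define the topology of $\X$, and recognise that resolution as the first page of the spectral sequence of the stratification by trees.

\section*{The Lie filtration and a resolution of $\calF$}

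We recall some classical facts \cite{Arnold,Cohen,GJ}. The operad $\Ger=H_*(\FM)$ is the Gerstenhaber operad, generated by a commutative product of degree $0$ and a Lie bracket of degree $1$. If $N$ is totally ordered, a $\ZZ$-basis of $\Ger(N)$ is obtained by choosing a partition of $N$, choosing on each block a left-normed Lie word that begins with the smallest letter, and multiplying these words. The ring $A(N)=H^*(\FM(N))$ is generated by the Arnold classes $\omega_\alpha$, which form a basis of $A^1(N)$ indexed by the two-element subsets of $N$. The cooperad structure consists of the ring homomorphisms
\[
\Delta_S\colon A(N)\to A(N/S)\otimes A(S),\qquad
\Delta_S\,\omega_\alpha=\begin{cases}1\otimes\omega_\alpha,&\alpha\subset S,\\ \omega_{\alpha/S}\otimes1,&\alpha\not\subset S.\end{cases}
\]
Let $\Ger_\infty$ be the cobar construction of this cooperad, graded so that the generators $A^j(N)$, $n\ge2$, have degree $2n-3-j$. It is the minimal model of $\Ger$. The generators $A^0(N)$ have odd degrees and generate a dg suboperad, the (shifted) operad $L_\infty$.

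\begin{definition}
We denote by $\calF_\infty$ the quotient of $\Ger_\infty$ by the ideal generated by the $A^0(N)$, $n\ge2$. We denote by $\calK\subset\Ger$ the suboperad spanned by the unit and the ideal generated by the bracket, that is, by the unit and the elements of positive degree.
\end{definition}

Thus $\calF_\infty$ is freely generated by the $A^j(N)$ with $j\ge1$. Up to regrading, it is the linear dual of the bar construction of $\calK$.

\begin{proposition}\label{prop:Koszul}
The assignment $\omega_\alpha\mapsto\mu^N_\alpha$, $A^{\ge2}(N)\mapsto0$ defines a quasi-isomorphism $\calF_\infty\to\calF$ over $\ZZ$, and the groups $\calF(N)$ are free.
\end{proposition}

The proof rests on a rewriting system for $\calK$. Put
\[
\kappa(a,b\,|\,I)=[a,b]\prod_{i\in I}i\ \in\calK,\qquad \kappa(a,b)=\kappa(a,b\,|\,\varnothing).
\]
We call the inputs $a,b$ \emph{active} and the inputs in $I$ \emph{passive}. The same words apply to the edges entering them, including the edges that come from leaves. A \emph{monomial} is a tree whose vertices are labelled by the operations $\kappa$. Fix a total order on the leaves, and compare disjoint subtrees by their smallest leaves. The Leibniz rule, the Jacobi identity and commutativity give the following identities in $\calK$, which we read as rewriting rules:
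\begin{align}
\kappa(\kappa(a,b\,|\,I),c\,|\,J)&\to\pm\kappa(\kappa(a,b),c\,|\,I,J)+\sum_{i\in I}\pm\kappa(i,c\,|\,\kappa(a,b\,|\,I\setminus i,J)),&&I\ne\varnothing,\tag{R1}\\
\kappa(c,d\,|\,\kappa(a,b\,|\,I),J)&\to\pm\kappa(c,d\,|\,\kappa(a,b\,|\,I,J)),&&J\neq\varnothing,\tag{R2}\\
\kappa(\kappa(b,c),a\,|\,J)&\to\pm\kappa(\kappa(a,b),c\,|\,J)\pm\kappa(\kappa(a,c),b\,|\,J),&&a<b,c,\tag{R3}\\
\kappa(a,b\,|\,\kappa(c,d\,|\,I))&\to\pm\kappa(c,d\,|\,\kappa(a,b\,|\,I)),&&a<b,c,d.\tag{R4}
\end{align}
Here the letters stand for arbitrary subtrees, and the signs will not matter. An internal edge of a monomial is \emph{reduced} if its two vertices do not form the left hand side of a rule.

\begin{lemma}\label{lm:rewriting}
The monomials all of whose internal edges are reduced form a basis of $\calK(N)$. Moreover, there is a function from monomials to a totally ordered set that strictly decreases whenever a rule is applied anywhere inside a monomial, for each term of the result.
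\end{lemma}

\begin{proof}
Suppose that all internal edges are reduced. By (R1), a vertex attached to an active input is binary. So the two active inputs of any vertex combine into a Lie word, which by (R3) is left-normed and begins with its smallest letter. By (R2), either all passive inputs of a vertex are leaves, or there is only one passive input. Hence the monomial represents a product $w_1\cdots w_r\prod_{i\in I}i$, where $r\ge1$, the $w_k$ are such Lie words of length at least two, and $I$ is the set of passive leaves of the vertex that forms $w_r$. By (R4), the smallest letters of $w_1,\ldots,w_r$ decrease. Each basis element of $\Ger(N)$ of positive degree is obtained exactly once, up to sign.

For the second claim we use three statistics. The first one is defined recursively by
\[
\nu(\text{leaf})=2,\qquad \nu(\kappa(a,b\,|\,I))=\nu(a)\nu(b)+\sigma(I),\qquad \sigma(I)=\sum_{i\in I}(\nu(i)+1).
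\]
It is strictly increasing in the value of each subtree. Rules (R2)--(R4) preserve $\nu$. In (R1), the value on the left is $(\nu(a)\nu(b)+\sigma(I))\nu(c)+\sigma(J)$. It exceeds the value of the first term on the right by $(\nu(c)-1)\sigma(I)>0$, and the value of the $i$-th summand by $(\nu(c)-1)(\nu(a)\nu(b)+\sigma(I\setminus i)+1)>0$.

The second statistic $\rho$ is the number of nonempty paths directed towards the root that consist of passive edges only. Rules (R3) and (R4) preserve $\rho$, because they only rearrange subtrees attached by active edges. Rule (R2) increases $\rho$. Indeed, the longest passive path starting at a given passive edge becomes one edge longer if it runs through $J$, and keeps its length otherwise.

The third statistic is the vector $\lambda$ of the distances from the leaves to the root, listed in the order of the leaves. In (R3) and (R4), the subtree $a$ moves away from the root, and it contains the smallest of the leaves whose distance changes. So $\lambda$ increases lexicographically. The function $(\nu,-\rho,-\lambda)$, with the lexicographic order, is therefore as required.
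\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Koszul}]
We use the filtration argument of Priddy and Hoffbeck \cite{Hoffbeck,Priddy}. By Lemma~\ref{lm:rewriting}, the bar construction of $\calK$ has a basis of monomials in which some internal edges are \emph{cut} and all the other internal edges are reduced. The pieces between the cuts are the vertices of the bar construction. The differential is a signed sum over all ways of mending one cut. If the mended edge is reduced, we get a basis element with the same underlying monomial. If it is not, we rewrite the merged piece, and get basis elements whose underlying monomials have strictly smaller values of the function from Lemma~\ref{lm:rewriting}.

Filter by that function. The associated graded complex is a direct sum over monomials, and the summand of a monomial is spanned by all subsets of its set of reduced edges. If there is a reduced edge, then mending this edge identifies one half of the summand with the other, so the summand is acyclic. Otherwise the summand has rank one, and all its edges are cut. It follows that the homology of the bar construction is concentrated in the span of the trees with all vertices decorated by $H_1(\FM)$, the extreme term of the complex, and that it is free.

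Dually, the homology of $\calF_\infty$ is free, and it equals the quotient of the free operad on the $A^1(N)$ by the differentials of the generators $A^2(N)$. The latter are spanned by the products $\omega_\alpha\omega_\beta$. The component of $\Delta_S(\omega_\beta\omega_\alpha)$ in $A^1\otimes A^1$ is $\omega_{\beta/S}\otimes\omega_\alpha$ if $S$ contains $\alpha$ but not $\beta$. It is $-\omega_{\alpha/S}\otimes\omega_\beta$ if $S$ contains $\beta$ but not $\alpha$, and it is zero otherwise. Up to an overall sign, the differential of $\omega_\beta\omega_\alpha$ is thus the difference of the two sides of \eqref{eq:rel}.
\end{proof}

\section*{Configurations going to infinity}

For $|S|\ge2$, let $\Sigma_S$ be the sphere of rays in $W_S$, and let $\overline W_S=W_S\sqcup\Sigma_S$ be the closed ball obtained by radial compactification. Then $C_S$ is open in $\Sigma_S$, and $U_S=C_S\sqcup W_S$ is open in $\overline W_S$. In particular, $U_S$ is an oriented manifold with interior $W_S$ and boundary $C_S$.

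Restricting configurations to all subsets $S\subset N$ with $|S|\ge2$, we define
\[
\FM(N)=\text{the closure of }C_N\text{ in }\prod_S\Sigma_S,\qquad
\B(N)=\text{the closure of }W_N\text{ in }\prod_S\overline W_S .
\]
For $n=1$, the spaces $W_N$, $\FM(N)$ and $\B(N)$ are points. The first formula is a standard description of the Fulton--MacPherson operad \cite{CS,GJ,Salvatore}. The space $\FM(N)$ is a compact manifold with corners, and its interior is the preimage of $C_N$ under the projection to $\Sigma_N$. As an operad of sets, $\FM$ is free on the $C_N$. The second formula is an instance of the many-body compactification of a vector space \cite{Kottke}. Closely related spaces are used in \cite{MW} to describe morphisms of homotopy algebras. We prove the few facts about $\B$ that we need.

Let $N=N_1\sqcup\cdots\sqcup N_k$, let $x\in\FM(k)$, and let $b_i\in\B(N_i)$. Define a point $x(b_1,\ldots,b_k)$ of $\prod_S\overline W_S$ as follows. If $S\subset N_i$, its $S$-component is that of $b_i$. Otherwise let $\bar S\subset\{1,\ldots,k\}$ index the blocks that meet $S$. The $S$-component is then the image of $x_{\bar S}$ under the embedding $\Sigma_{\bar S}\to\Sigma_S$ induced by the surjection $S\to\bar S$. This formula is continuous and associative, and for $b_i\in\FM(N_i)$ it is the composition in $\FM$.

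\begin{lemma}\label{lm:B}
The points of $\B(N)$ are precisely the points $x(w_1,\ldots,w_k)$ with $k\ge1$, $x\in\FM(k)$ and $w_i\in W_{N_i}$, and this expression is unique up to the numbering of the blocks. In particular, $\B$ is a left $\FM$-module containing $\FM$. The projection $\B(N)\to\overline W_N$ is a homeomorphism over $U_N$. The complement $\D(N)=\B(N)\setminus U_N$ is the union of the images of the maps $\FM(k)\times\prod_i\B(N_i)\to\B(N)$ with $1<k<n$.
\end{lemma}

\begin{proof}
Take a sequence in $W_N$ that converges in $\prod_S\overline W_S$. Each difference $z_i-z_j$ either converges or tends to infinity. This divides $N$ into blocks $N_1,\ldots,N_k$, on which the configurations converge to some $w_i\in W_{N_i}$. Choose one point in each block. Along a subsequence, the chosen points converge to some $x\in\FM(k)$. If $S$ meets several blocks, the $S$-component of the sequence differs by a bounded vector from the pull-back of the $\bar S$-component of the chosen points, and the latter tends to infinity. So the limit is $x(w_1,\ldots,w_k)$.

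Conversely, given $x$ and the $w_i$, approximate $x$ by configurations, dilate them so that all mutual distances tend to infinity, and put a copy of $w_i$ at the $i$-th point. This sequence converges to $x(w_1,\ldots,w_k)$. The blocks, the $w_i$ and $x$ can all be read off from the components of that point. Associativity now shows that $\B$ is closed under the action of $\FM$.

The $N$-component of $x(w_1,\ldots,w_k)$ lies in $W_N$ exactly when $k=1$. It lies in $C_N$ exactly when $k=n$ and $x$ is an interior point. So the projection is a proper bijection over $U_N$, hence a homeomorphism there. At the remaining points, either $1<k<n$, or $k=n$ and $x$ is decomposable in $\FM$. This gives the description of $\D(N)$.
\end{proof}

Lemma~\ref{lm:B} identifies $\B(N)$ with a subset of $\X(N)$, in such a way that the action of $\FM$ is given by the composition in $\X$. For a tree $T$, put $\B_T=\prod_v\B(\inp(v))$. Let $\D_T\subset\B_T$ be the subspace where at least one factor lies in $\D$. Composition in $\X$ gives a surjection
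\[
\gamma\colon\coprod_T\B_T\to\X(N).
\]

\begin{definition}
We give $\X(N)$ the quotient topology defined by $\gamma$. We denote by $\X^p(N)$ the subset of the decorated trees with at least $p$ vertices.
\end{definition}

\begin{proposition}\label{prop:cells}
The operad $\X$ is an operad of compact Hausdorff spaces. The space $\X^p(N)$ is obtained from $\X^{p+1}(N)$ by attaching the spaces $\B_T$ along $\D_T$, for all trees $T$ with $p$ vertices. The pairs $(\B_T,\D_T)$ are triangulable.
\end{proposition}

\begin{proof}
The pairs in question are compact and semialgebraic, hence triangulable. Give $\X^p(N)$ the quotient topology from the union of the $\B_T$ with at least $p$ vertices, and use descending induction on $p$, starting from the empty set. Let $T$ have $p$ vertices. By Lemma~\ref{lm:B}, the space $\D_T$ is the union of finitely many continuous images of compact spaces, each obtained by replacing one factor of $\B_T$ with some $\FM(k)\times\prod_i\B(N_i)$. Each of these is a subspace of some $\B_{T'}$, where $T'$ has more than $p$ vertices, and the two maps to $\X(N)$ agree. A continuous surjection of compact Hausdorff spaces is a quotient map, so $\gamma\colon\D_T\to\X^{p+1}(N)$ is continuous.

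The space obtained by attaching the $\B_T$ along these maps is compact Hausdorff, and it contains $\X^{p+1}(N)$ as a closed subspace. It is in bijection with $\X^p(N)$, since $\B_T\setminus\D_T=\prod_vU_{\inp(v)}$. The union of the $\B_T$ with at least $p$ vertices maps onto it continuously, so its topology is the quotient topology. This completes the induction. Finally, $\gamma\times\gamma$ is a quotient map for the same reason as above, so the compositions of $\X$ are continuous.
\end{proof}

We shall also need to forget points. For a nonempty subset $N'\subset N$, discarding components gives a projection $\B(N)\to\B(N')$, which maps $\FM(N)$ to $\FM(N')$. Given a point of $\B_T$, delete the branches of $T$ with no leaves in $N'$, project the decorations accordingly, and erase the vertices left with one input. The formula for $x(b_1,\ldots,b_k)$ shows that this procedure commutes with expanding a decoration $x(b_1,\ldots,b_k)$ into a tree. Such expansions bring any point to the form in which all decorations lie in $U$. So the procedure descends to a continuous map $\X(N)\to\X(N')$. These maps are compatible with compositions, and they extend $\X$ to an operad $\X_+$ with one point in arity zero.

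\section*{Main result}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Part (ii) is Proposition~\ref{prop:Koszul}, since $\calF_\infty$ is dual to the bar construction of $\calK$.

\smallskip
(i) The filtration by the subspaces $\X^p(N)$ is finite and compatible with compositions, so it gives a spectral sequence of operads converging to $H_*(\X)$. It restricts to the usual filtration of $\FM$. For $\FM$, the first page is the free operad on the Borel--Moore homology groups
\[
H^{\mathrm{BM}}_{2n-3-j}(C_N)\cong A^j(N).
\]
By Lefschetz duality, the boundary maps to the faces of $\FM(N)$ are the maps $\Delta_S$. Thus $E^1(\FM)=\Ger_\infty$ as a dg operad, and $E^2(\FM)=E^\infty(\FM)=\Ger$. This is the computation of Getzler and Jones \cite[Sec.~3]{GJ}.

For $\X$, we have $H_*(\B(N),\D(N))=H^{\mathrm{BM}}_*(U_N)$. Consider the exact sequence
\[
\cdots\to H^{\mathrm{BM}}_{i+1}(W_N)\to H^{\mathrm{BM}}_i(C_N)\to H^{\mathrm{BM}}_i(U_N)\to H^{\mathrm{BM}}_i(W_N)\to\cdots .
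\]
The homology of the vector space $W_N$ is generated by its fundamental class. The connecting map sends this class to the fundamental class of the boundary $C_N$, which generates $A^0(N)$. Therefore $H^{\mathrm{BM}}_*(U_N)=A(N)/A^0(N)$, a free abelian group. By Proposition~\ref{prop:cells} and the K\"unneth formula, $E^1(\X)$ is the free operad on these groups. The inclusion $\FM\subset\X$ induces a surjection of dg operads $E^1(\FM)\to E^1(\X)$, whose kernel is generated by the $A^0(N)$. Hence
\[
E^1(\X)=\calF_\infty,\qquad E^2(\X)=\calF ,
\]
the second equality being Proposition~\ref{prop:Koszul}.

The part of $\calF(n)$ spanned by the trees with $p$ vertices has degree $\sum_v(2|\inp(v)|-4)=2(n-1-p)$. All these degrees are even, so the spectral sequence degenerates. In each arity and degree only one value of $p$ occurs, so there is no extension problem, and $H_*(\X)\cong\calF$ as operads. Changing the signs of all generators if necessary, we may assume that the binary generator is the class of a point. We record that
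\begin{equation}\label{eq:top}
H_i(\X(n))=0\quad\text{for } n\ge2 \text{ and } i>2n-4 .
\end{equation}

\smallskip
(iii) We work over $\QQ$. The operad $\FM$ is formal \cite{Salvatore,Tamarkin} and $\Ger_\infty$ is cofibrant, so there is a quasi-isomorphism $g\colon\Ger_\infty\to\Ch(\FM)$. Filter $\Ger_\infty$ and $\calF_\infty$ by the number of vertices; each of them is then its own first page. Any operad map from one of them to $\Ch(\FM)$ or $\Ch(\X)$ preserves the filtrations, because $\X^1(n)=\X(n)$ for $n\ge2$. Both second pages for $g$ are concentrated on binary trees, so $E^2(g)=H_*(g)$. Thus $E^1(g)$ is a quasi-isomorphism of minimal operads, and hence an isomorphism.

Let $f_0\colon\Ger_\infty\to\Ch(\X)$ be the composite of $g$ with the inclusion. We construct a homotopy $h\colon\Ger_\infty\to\Ch(\X)[t,dt]$ from $f_0$ to a map $f_1$ that kills the generators of $L_\infty$. We use induction on the arity. For a generator $y\in A^{j}(N)$ with $j\ge1$, put
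\[
h(y)=f_0(y)+\int_0^th(dy),
\]
where $\int_0^t$ is the usual homotopy between the identity and the evaluation at $t=0$. For the generator $y\in A^0(N)$, the value of the same expression at $t=1$ is a cycle, since $f_1(dy)=0$ by induction. Its degree is odd, so by (i) it is the boundary of a chain $c$, which we may take to be $S_n$-invariant. In this case we subtract $d(tc)$ from the expression. This defines $h$, and $f_1$ factors through a map $\bar f\colon\calF_\infty\to\Ch(\X)$.

Since $dy$ is decomposable, $h(dy)$ is supported on $\X^2(N)$. So $f_0(y)$ and $f_1(y)$ have the same class in $H_*(\X(N),\X^2(N))$, that is, $E^1(f_0)=E^1(f_1)$. The map $E^1(f_0)$ is surjective, hence so is $E^1(\bar f)\colon\calF_\infty\to\calF_\infty$. By finite-dimensionality it is an isomorphism, and so $\bar f$ is a quasi-isomorphism. Thus $\Ch(\X)\simeq\calF_\infty\simeq\calF$, and the inclusion of $\FM$ is modelled by the projection $\Ger_\infty\to\calF_\infty$. Finally, $\calF_\infty$ is the pushout of $\mathbf1\leftarrow L_\infty\to\Ger_\infty$. This is a homotopy pushout, since all three operads are cofibrant and the second map is a cofibration.

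\smallskip
(iv) The odd derivation of $A(N)$ that sends every $\omega_\alpha$ to $1$ is an $S_n$-equivariant differential. Multiplication by any $\omega_\alpha$ is a contracting homotopy for it. Hence $\sum_{j\ge1}(-1)^{j-1}[A^j(N)]$ is the class of the trivial representation. The equivariant Euler characteristic of $\calF_\infty$ is therefore that of the free operad with one even symmetric generator in each arity $n\ge2$, which is spanned by trees. The homology of $\calF_\infty$ is even, so the first claim follows.

Give $A^j(N)$ the weight $n-1-j$. The differential of $\calF_\infty$ preserves the total weight, which on $\calF$ is half of the degree. By \cite{Arnold}, the weighted Euler characteristic of the generators of arity $n$ is $q^{n-1}-(q-1)(q-2)\cdots(q-n+1)$. The exponential generating series of these polynomials is $(e^{qx}-(1+x)^q)/q$. It remains to recall that the series of a free operad is inverse to $x$ minus the series of its generators.
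\end{proof}

\section*{Tensor products of $F$-manifolds}

We return to the setting of Theorem~\ref{th:tensor}. For a germ of a manifold $Y$, let $\calS_Y=\operatorname{Sym}_{\calO_Y}\calT_Y$ be the Poisson algebra of fibrewise polynomial functions on $T^*Y$. An ideal of a Poisson algebra is \emph{involutive} if it is closed under the bracket. Let $\tau\colon Y\to P$ be a map to a manifold with a unital commutative associative product on $\calT_P$. Then $d\tau$ extends to an algebra homomorphism $\calS_Y\to\tau^*\calT_P$. We denote its kernel by $J_\tau$, and call $\tau$ \emph{generating} if it is surjective. We write $J_P$ for $J_{\id}$. By a theorem of Hertling, Manin and Teleman \cite[Th.~2.5]{HMT}, $P$ is an $F$-manifold if and only if $J_P$ is involutive. In these terms, a tensor product is a generating map $\tau\colon M\times M'\to P$ such that $J_\tau$ is generated by $J_M$ and $J_{M'}$.

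\begin{lemma}\label{lm:restrict}
Let $J$ be an involutive ideal of a Poisson algebra, and let $u_1,\ldots,u_r$ be Poisson commuting elements. If $f,g\in J+(u)$ Poisson commute with all the $u_i$, then $\{f,g\}\in J+(u)$. Consequently, $J_\tau$ is involutive for every map $\tau\colon Y\to P$ to an $F$-manifold.
\end{lemma}

\begin{proof}
Choose $f-\sum u_ia_i$ and $g-\sum u_ib_i$ in $J$. Their bracket lies in $J$, and by the Leibniz rule it is congruent to $\{f,g\}$ modulo $(u)$.

For the second claim, let $x$ and $y$ be coordinates on $Y$ and $P$, and put $u=y-\tau(x)$. The ideal $J\subset\calS_{Y\times P}$ generated by $\calT_Y$ and $J_P$ is involutive, and $\calS_{Y\times P}/(J+(u))=\tau^*\calT_P$. In the chart $(x,u)$, the functions of $x$ and of the conjugate momenta form a copy of $\calS_Y$ that commutes with $u$. It maps to $\tau^*\calT_P$ by means of $d\tau$, so its intersection with $J+(u)$ is $J_\tau$.
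\end{proof}

The uniqueness of tensor products comes from an unfolding argument. Hertling and Manin \cite{HM04} use an argument of this kind for meromorphic connections, and Kim and Sabbah \cite{KS} apply theirs to tensor products of Frobenius manifolds.

\begin{lemma}\label{lm:unique}
Let $\tau\colon Y\to P$ and $\tilde\tau\colon Y\to\tilde P$ be generating maps to $F$-manifolds, and suppose that $J_\tau=J_{\tilde\tau}$. Then there is a unique isomorphism of $F$-manifolds $f\colon P\to\tilde P$ with $f\tau=\tilde\tau$.
\end{lemma}

\begin{proof}
We first prove an extension property. \emph{Let $\varphi\colon Z\to P$ be a map whose restriction to a submanifold $Z_0$ is generating, and let $\psi_0\colon Z_0\to\tilde P$ be a generating map with $J_{\psi_0}=J_{\varphi|Z_0}$. Then $\psi_0$ has a unique extension $\psi\colon Z\to\tilde P$ with $J_\psi=J_\varphi$.}

If two generating maps have the same ideal, so do their restrictions to any submanifold. By induction on the codimension, we may therefore assume that $Z_0=\{y=0\}$ in coordinates $(x,y)$, with conjugate momenta $(\xi,\eta)$. By Nakayama's lemma, the $\xi$'s generate $\varphi^*\calT_P$. So $J_\varphi$ contains an element $\eta-\Phi(x,y,\xi)$. The ideal $J_\psi$ contains this element exactly when
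\[
\partial_y\psi=\Phi(x,y,\partial_x\psi),
\]
where the polynomial $\Phi$ is evaluated in the algebra $\psi^*\calT_{\tilde P}$. This is a Cauchy--Kovalevskaya system, so it has a unique solution $\psi$ extending $\psi_0$, in the formal and in the holomorphic setting.

For that solution, the hypothesis on $\psi_0$ gives $J_\varphi+(y)=J_\psi+(y)$. By Lemma~\ref{lm:restrict}, both $J_\varphi$ and $J_\psi$ are stable under the derivation $\delta=\{\eta-\Phi,-\}$, and $\delta y=1$. The image $Q$ of $J_\varphi$ in $\calA=\calS_Z/J_\psi$ is thus $\delta$-stable and lies in $y\calA$. Suppose that $Q\subset y^k\calA$ with $k\ge1$, and let $y^ka\in Q$. Then $ky^{k-1}a=\delta(y^ka)-y^k\delta a$ lies in $y^k\calA$, so $y^ka\in y^{k+1}\calA$. Since $\calA$ is a free $\calO_Z$-module of finite rank, it follows that $Q=0$, that is, $J_\varphi\subset J_\psi$. The opposite inclusion holds by the same argument. This proves the extension property.

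Now choose a submanifold $Y_0\subset Y$ whose tangent space at the origin is a complement to the kernel of $d\tau$, which is also the kernel of $d\tilde\tau$. The restrictions of $\tau$ and $\tilde\tau$ to $Y_0$ are generating, and $\tau$ embeds $Y_0$ in $P$. Apply the extension property to $\varphi=\id_P$ and $Z_0=\tau(Y_0)$. We obtain a unique map $f\colon P\to\tilde P$ with $J_f=J_P$ and $f\tau=\tilde\tau$ on $Y_0$. As $f$ is generating, the equality $J_f=J_P$ says precisely that $df$ is an isomorphism of algebras. The maps $f\tau$ and $\tilde\tau$ have the same ideal and agree on $Y_0$, so they coincide, again by the extension property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tensor}]
Identify $M$ and $M'$ with the germs at $0$ of vector spaces $V$ and $V'$ in such a way that $e$ and $e'$ are constant. Taking $X_1=X_2=e$ in \eqref{eq:HM} gives $\Lie_e(\circ)=0$. So the structure constants of $M$ are invariant under translations along $e$, and similarly for $M'$. Let $P$ be the germ of $V\otimes V'$ at $0$, and put
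\[
\tau(t,t')=t\otimes e'+e\otimes t' .
\]

\smallskip
(i) We construct a product on $\calT_P$. Let $(x,p)$, $(x',p')$ and $(\Theta,\Pi)$ be the canonical coordinates on $T^*M$, $T^*M'$ and $T^*P$. The ideal $J_M$ is generated by $p(e)-1$ and the elements $p(a)p(b)-p(a\circ_xb)$ for $a,b\in V$. Let $J_0$ be the involutive ideal generated by $J_M$, $J_{M'}$ and the components of $\Pi$. Apply to it the canonical transformation generated by the Hamiltonian $\Theta(p,p')$, namely the substitution
\[
x\mapsto x+\Theta(p'),\qquad x'\mapsto x'+\Theta(p),\qquad\Pi\mapsto\Pi-p\otimes p',
\]
which fixes $p$, $p'$ and $\Theta$. Here $\Theta(p')\in V$ and $\Theta(p)\in V'$ are the contractions. We obtain an involutive ideal $J$. To make sense of the substitution, we regard both ideals as ideals of germs along the finite sets of their zeros with $x=x'=\Theta=0$.

The quotient by $J_0$ is finite and free over $\calO_{M\times M'\times P}$. So the isomorphic quotient $\calA$ by $J$ is Cohen--Macaulay of pure dimension $\dim(M\times M'\times P)$. Moreover,
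\[
\calA/(x,x',\Theta)=T_0M\otimes T_0M' .
\]
Thus $(x,x',\Theta)$ is a system of parameters, and $\calA$ is finite and free over $\calO_{M\times M'\times P}$. By Nakayama's lemma, the components of $\Pi=p\otimes p'$ form a basis. Consequently $\calT_P\to\calA/(x,x')$ is an isomorphism of $\calO_P$-modules, and we use it to define a unital product on $\calT_P$. The ideal $J_P=\calS_P\cap(J+(x,x'))$ is involutive by Lemma~\ref{lm:restrict}, so $P$ is an $F$-manifold.

Explicitly, the tangent algebra at $\Theta$ is generated by $p$ and $p'$, subject to $p(e)=p'(e')=1$ and
\[
p(a)p(b)=p\bigl(a\circ_{\Theta(p')}b\bigr),\qquad p'(a')p'(b')=p'\bigl(a'\circ_{\Theta(p)}b'\bigr).
\]
The tangent vector $a\otimes a'$ is the element $p(a)p'(a')$. For $\Theta=\tau(t,t')$, we have $\Theta(p')=t+p'(t')e$ and $\Theta(p)=t'+p(t)e'$. By translation invariance, the relations become those of $T_tM\otimes T_{t'}M'$. Hence $(P,\tau)$ is a tensor product.

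Uniqueness follows from Lemma~\ref{lm:unique}. Any iterated tensor product of $M_1,\ldots,M_r$ receives a generating map from $M_1\times\cdots\times M_r$ whose ideal is generated by the $J_{M_i}$. So Lemma~\ref{lm:unique} also provides the associativity and symmetry isomorphisms, and shows that all coherence diagrams commute. The one-dimensional $F$-manifold is a unit object, with $\tau(t,s)=t+se$.

\smallskip
(ii) By \eqref{eq:top}, forgetting a point sends each generator of $H_*(\X)$ of arity at least three to zero. It sends the binary generator to the identity. Since $e$ is a constant unit and $\Lie_e(\circ)=0$, substituting $e$ into a generator has the same effect. Hence $V$ is an algebra over $H_*(\X_+)$, and so is $V'$. The diagonal makes $V\otimes V'$ such an algebra too. By Lemma~\ref{lm:Taylor}, this is an $F$-manifold structure on $P$, with unit $e\otimes e'$.

We compute $(a\otimes e')\circ(b\otimes b')$ at the point $\tau(t,t')$. Its term of bidegree $(i,j)$ in $(t,t')$ is
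\[
\frac1{i!\,j!}\,\mu\bigl(a\otimes e',b\otimes b'\,\big|\,(t\otimes e')^i,(e\otimes t')^j\bigr),
\]
where the exponents denote repetitions. Forget the inputs that receive $e$ in the first factor, and those that receive $e'$ in the second. The term is then given by the image of the class $\mu$, of degree $2i+2j$, under a map
\[
\X(i+j+2)\to\X(i+2)\times\X(j+1).
\]
If $j\ge1$, the target has no homology above degree $2i+2j-2$ by \eqref{eq:top}, so the term vanishes. If $j=0$, the map is the identity. Hence multiplication by $a\otimes e'$ at $\tau(t,t')$ is $(a\circ_t-)\otimes\id$. Symmetrically, multiplication by $e\otimes a'$ is $\id\otimes(a'\circ_{t'}-)$. By associativity, the tangent algebra at $\tau(t,t')$ is $T_tM\otimes T_{t'}M'$. So $(P,\tau)$ is a tensor product.

\smallskip
(iii) The tensor product of Frobenius manifolds is defined in flat coordinates by the diagonals of the spaces $\Mbar_{0,n+1}$, and a flat unit acts through the forgetful maps \cite{Kaufmann,KM96}. These spaces have real dimension $2n-4$, so they satisfy \eqref{eq:top}. The computation in (ii) therefore applies word for word. In the holomorphic case, the product of Frobenius manifolds converges by \cite{Kaufmann}, and the identities just obtained hold between convergent series.

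Finally, let $F(x,t)$ and $G(y,t')$ be semiuniversal unfoldings of $f$ and $g$, with bases $M$ and $M'$. The Kodaira--Spencer maps identify $\calT_M$ and $\calT_{M'}$ with the relative Jacobi algebras \cite[Ch.~5]{Hertling}. The unfolding $F+G$ of $f+g$ is induced by a map $\tau$ from $M\times M'$ to the semiuniversal base $P$. Then $\tau^*\calT_P$ is the relative Jacobi algebra of $F+G$, which is $\calT_M\boxtimes\calT_{M'}$. The vector $d\tau(a,a')$ corresponds to the class of $a(F)+a'(G)$, as Definition~\ref{def:tensor} requires.
\end{proof}

\section*{Concluding remarks}

\subsection*{Homotopy Gerstenhaber algebras}
A $\Ger_\infty$-algebra whose $L_\infty$-operations of arity at least two vanish is an $\calF_\infty$-algebra. When its homology is finite-dimensional, Lemma~\ref{lm:Taylor} makes that homology a formal $F$-manifold; this is the unobstructed case of Merkulov's theorem \cite{Merkulov}. Proposition~\ref{prop:Koszul} shows that nothing is missing from his picture: the operad of natural operations $H_*(\calF_\infty)$ has no generators and no relations beyond those of an $F$-manifold. By rectification \cite[Sec.~11.4]{LV}, in characteristic zero every such algebra is quasi-isomorphic to a dg algebra over $\calF$. In the latter, commutativity, associativity and the Hertling--Manin condition all hold strictly.

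\subsection*{Comparison with moduli spaces of curves}
Sending each $\mu^N_\alpha$ to the fundamental class of $\Mbar_{0,n+1}$ defines a surjection from $\calF$ onto the homology of the operad of stable curves. Indeed, \eqref{eq:rel} then says that the sum of the boundary divisors separating $\alpha$ from the output does not depend on $\alpha$, which is a consequence of Keel's relations. This surjection corresponds to forgetting the flat structure. The Betti numbers of $\X(3)$ violate Poincar\'e duality, so, unlike in the flat case, no operad of closed oriented manifolds can have $\calF$ as its graded homology. It would be interesting to find a presentation of the rings $H^*(\X(n))$ in the spirit of Keel's presentation of $H^*(\Mbar_{0,n+1})$.

\end{document}
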